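\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\cl}{\operatorname{cl}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Two Generators for Uniform Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20F05, 11F06; Secondary 22E40}

\begin{abstract}
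Every cocompact lattice in a simple Lie group of sufficiently large real
rank, not of type A, has a subgroup of finite index with {\bf two}
generators. Consequently the number of generators of any lattice in such a
group is at most a constant times the logarithm of its covolume.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of generators of a {\bf uniform} lattice, up
to finite index. Sharma and Venkataramana \cite{SV} showed that a non-uniform
lattice of higher rank has a subgroup of finite index with three generators.
Meiri \cite{Me}, answering a question of Lubotzky \cite{Lu}, lowered the
number to two for lattices contained in $SL(n,\Z)$, $n\geq 3$. Both proofs
rest on theorems, going back to Tits \cite{T}, on generation by unipotent
elements. A uniform lattice has no such elements. Our main result is the
following.

\begin{theorem}\label{main}
There is an absolute constant $r_0$ with the following property. Let $H$ be a
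connected semi-simple Lie group with trivial centre and no compact factors.
Suppose that some simple factor of $H$ has real rank at least $r_0$ and is not
of type A. Then every irreducible {\bf uniform} lattice in $H$ has a subgroup
of finite index generated by {\bf two} elements.
\end{theorem}

The theorem applies to every subgroup of finite index, so the two-generated
subgroups can be taken arbitrarily small. The proof also covers the lattices
of type A defined by hermitian forms over fields, including the usual uniform
lattices in $SL(n,\R)$ (Theorem \ref{forms}). The constant $r_0$ is very large
and we do not compute it. Groups of small rank, and the remaining lattices of
type A, are not treated.

Write $d(\Gamma)$ for the least number of generators of $\Gamma$ (topological
generators, if $\Gamma$ is profinite), and $\widehat\Gamma$ for the profinite
completion.

\begin{corollary}\label{cor}
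{\rm (a)} For $\Gamma$ as in Theorem \ref{main},
$d(\widehat\Gamma)\leq d(\Gamma)\leq d(\widehat\Gamma)+2$.

{\rm (b)} Let $H$ be as in Theorem \ref{main} and simple, with Haar measure
normalised so that all covolumes are at least $2$. There is a constant $C(H)$
such that every lattice $\Gamma\subset H$ satisfies
\[ d(\Gamma)\leq C(H)\log \operatorname{vol}(H/\Gamma). \]
\end{corollary}

Lubotzky and Slutsky \cite{LS} deduced the bound (b) for non-uniform lattices
from \cite{SV}. They also showed that no smaller order of growth is possible
for uniform lattices, so (b) is sharp. For uniform lattices of covolume $v$,
Ab\'ert, Gelander and Nikolov \cite{AGN} conjectured that $d(\Gamma)=o(v)$.
This was proved by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} for
torsion-free lattices and by Slutsky \cite{Sl} in general. In congruence
towers, \cite{Sl} improves on the linear bound by a power of $\log v$.

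The proof of Theorem \ref{main} has three steps. An isometry $g$ of a small
hermitian space $V_0$ can be transported to a large space along any isometric
embedding. If $g$ acts on two orthogonal copies of $V_0$ at once, the result is
unchanged when the two copies are rotated into each other. In section 3 we
combine this identity with Ratner's theorem. We obtain a finite set $F$ of
embeddings such that the corresponding copies of an integral $g$ of infinite
order generate an arithmetic group. The size of $F$ depends on the number field,
and we have no control over it.

The second step removes this dependence. In sections 4 and 5.1 we show that
all these copies, for a suitable $g$, lie in a group with an {\bf absolutely}
bounded number of generators. Commutators allow us to intersect subspaces with
commuting projections. The number field is then reached from one primitive
element, by polynomial interpolation. In the last step (section 5.2) the
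bounded set of generators is packed into one element, and a second element
unpacks it.

Several ideas are borrowed. The identity above is the one behind Gleason's
frame functions \cite{Gl}, and the compactness argument of section 3 is in the
manner of Bieri and Geoghegan \cite{BG}. Proposition \ref{enlarge} is a case of
a question of Nori, studied in \cite{CV}. The Boolean families of section 4
come from the partial Boolean algebras of Kochen and Specker; Conway and Kochen
\cite{CK} found that finitely many projections can generate an infinite one.
Lemma \ref{split} was suggested by the ``linear combinations of unitaries'' of
quantum computation \cite{CW}. Lemma \ref{spin} is an argument of Venkataramana
(see \cite{LZ}), and section 4.2 uses the familiar factorisation of polynomial
loops \cite{PS}. The packing is the wreath product device of B.~H. and
H.~Neumann \cite{NN}.

Finally, some notation. Algebraic groups are defined over a number field $K$,
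and arithmetic subgroups are those commensurable with the group of
$O_K$-points. As in \cite{SV}, $\Lambda\geq\Delta$ means that
$\Lambda\cap\Delta$ has finite index in $\Delta$. The identity component of a
Lie group $G$ is $G^0$.

\section{Preliminary results on hermitian forms}

\subsection{Notation}
Let $D$ be $K$, a quadratic extension of $K$, or a quaternion division algebra
over $K$, with its standard involution. Fix $\epsilon=\pm1$, with $\epsilon=1$
unless $D$ is a quaternion algebra. A {\it space} is a finite dimensional
right $D$-vector space with a non-degenerate $\epsilon$-hermitian form;
dimensions are taken over $D$. We write $\Gamma(X)$ for any arithmetic subgroup
of $SU(X)$. If $X'\subset X$, then $U(X')$ acts trivially on $X'^\perp$. We
shall prove the following.

\begin{theorem}\label{forms}
There is an absolute constant $r_0$ such that the following holds. Let $V$ be
an anisotropic space such that $SU(V)(K_{v_0})$ has real rank at least $r_0$
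for some archimedean place $v_0$. Then every arithmetic subgroup of $SU(V)$ has
a subgroup of finite index generated by two elements.
\end{theorem}

If $M$ is a quadratic space over $K$, then $X\otimes M$ is a space. We give
$K^n$ the form with orthonormal basis $e_1,\dots,e_n$. A $D$-linear map
$\lambda:X\ra X'$ with adjoint $\lambda^*$ is a {\it similitude} if its {\it
ratio} $\lambda^*\lambda$ lies in $K^\times$, and an {\it isometry} if the
ratio is $1$. Two maps are {\it orthogonal} if $\lambda^*\mu=0$. For a
similitude $\lambda$ and $g\in U(X)$, put
\[ \phi_\lambda(g)=1+(\lambda^*\lambda)^{-1}\lambda(g-1)\lambda^*\in U(X'). \]
Mutually orthogonal similitudes $\lambda_1,\dots,\lambda_k$ span over $K$ a
quadratic space $\cS$, with form $\lambda^*\mu$. Evaluation embeds
$X\otimes\cS$ isometrically in $X'$, and
\begin{equation}\label{span}
\phi_{\lambda_1}(g)\cdots\phi_{\lambda_k}(g)=g\otimes 1\in U(X\otimes\cS).
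\end{equation}
In particular the product depends only on $\cS$.

For an archimedean place $v$, put $X_v=X\otimes_KK_v$, a module over $D_v$, and
$X_\infty=\prod_v X_v$. Call $v$ a {\it signature place} if the groups $U(X_v)$
have the form $O(p,q)$, $U(p,q)$ or $Sp(p,q)$. We normalise the signature
$(p_v,q_v)$ so that $p_v+q_v=\dim X$, allowing half-integers. At the other
places a non-degenerate form is determined by its module. We use Witt's
extension theorem freely, and also the following standard facts.

\smallskip
(H) If $\dim X'\geq\dim X+4$, and $p_v(X)\leq p_v(X')$, $q_v(X)\leq q_v(X')$ at
every signature place, then $X$ embeds isometrically in $X'$ (the Hasse
principle, \cite[Ch.~10]{Sc}). This includes the case of quadratic spaces.

(D) Let $G$ be absolutely almost simple, with $G(K_{v_0})$ non-compact. An
arithmetic subgroup is Zariski dense in $R_{K/\Q}G$. The closure of its image in
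the product of the archimedean $G(K_v)$, $v\neq v_0$, contains the identity
component \cite[Theorems 4.10, 7.12]{PR}.

(N) If moreover $G(K_{v_0})$ has real rank at least two, every non-central
normal subgroup of an arithmetic subgroup has finite index \cite{M}.

(C) Let $X'\subset X_v$ be a non-degenerate submodule with $X'^\perp\neq0$. At a
signature place, suppose that every sign occurring in $X_v$ occurs in
$X'^\perp$. Then $U(X_v)=SU(X_v)^0\,U(X'^\perp)$. Hence every isometry $X'\ra
X_v$ extends to an element of $SU(X_v)^0$.

\subsection{The spaces $M(n)$}
Fix $V$ and $v_0$ as in Theorem \ref{forms}, with $r_0$ large. Choose the signs
at the signature places so that $p_v(V)\geq q_v(V)$. Let $S$ be the set of
signature places other than $v_0$. Since $V$ contains no hyperbolic plane, (H)
gives a signature place $v_1$ with $q_{v_1}(V)<1$. Clearly $v_1\in S$.

By weak approximation, choose a line $L\subset V$ which is positive definite at
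all signature places. Choose $\delta\in K$ which is positive at the places in
$S$ and negative at all other real places. Put
\[ M(n)=\langle 1,\delta\rangle\otimes K^n. \]
This is positive definite at $v_1$, hence anisotropic. The space $M(2)$ is the
norm form of the quaternion algebra $B=(-1,-\delta)$, which splits at $v_0$.
Put
\[ V_0=L\otimes B,\qquad W=V_0\otimes K^{16}. \]
These have dimensions $4$ and $64$ and are positive definite at $S$. If $v_0$ is
a signature place, their signatures there are $(2,2)$ and $(32,32)$. Left
multiplication embeds $SL_1(B)$ in $SU(V_0)$. Call a space {\it large} if it is
anisotropic and contains a copy of $W$.

\subsection{Frames}
A {\it frame} of $\Hom_D(X,X')$ is a $K$-basis $\mu_1,\dots,\mu_s$ of
similitudes such that $\mu_i^*\mu_j$ has trace zero over $K$ for $i\neq j$.
Taking traces, we see that a similitude $\lambda=\sum a_i\mu_i$ satisfies
\begin{equation}\label{pyth}
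\lambda^*\lambda=\sum a_i^2\,\mu_i^*\mu_i .
\end{equation}

The algebra $\End_K\langle1,a\rangle$ has the frame $1,\alpha,\beta,\alpha\beta$,
where $\alpha=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\beta=\left(\begin{smallmatrix}0&-a\\1&0\end{smallmatrix}\right)$. The algebra
$\End_D(L)=D$ has a standard basis $\{1\}$, $\{1,i\}$ or $\{1,i,j,ij\}$ as a
frame; if $\epsilon=-1$, take $i$ to be the value of the form on the basis vector
of $L$. Tensor products of frames are frames. Hence $\Hom_D(V_0,W)$ has a frame,
of size at most $1024$. If $n$ is a power of two, $\End_KM(n)$ has a frame
containing $1$.

\begin{lemma}\label{split}
Let $\mu_1,\dots,\mu_s$ be a frame of $\Hom_D(X,X')$, with $s\geq4$. Put $m=s!$
and let $e\in\Q^m$ be a unit vector. There are vectors $f_{ki}\in\Q^m$,
$1\leq k,i\leq s$, with the following properties.

{\rm (a)} For each $k$, the vectors $f_{k1},\dots,f_{ks}$ are mutually
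orthogonal, and $\langle f_{ki},f_{ki}\rangle=\langle f_{ki},e\rangle=1/s$.

{\rm (b)} If $\lambda=\sum a_i\mu_i$ is a similitude, the maps
\[ \lambda_k=\sum_i a_i\,\mu_i\otimes f_{ki}:X\ra X'\otimes K^m \]
are mutually orthogonal similitudes of ratio $\lambda^*\lambda/s$, and
$\sum_k\lambda_k=\lambda\otimes e$.
\end{lemma}

\begin{proof}
Identify $\Q^m$ with the functions on the symmetric group on $s$ letters. Let
$f'_{ki}$ be the characteristic function of $\{\pi:\pi(k)=i\}$. Since $4$ divides
$m$, multiplication by a rational quaternion gives a similitude of $\Q^m$ of
ratio $1/m$. Composing it with a reflection, we may assume that it takes the
constant function $1$ to $e$. Let $f_{ki}$ be the image of $f'_{ki}$.

Then (a) holds and $\sum_kf_{ki}=e$. For $k\neq l$, the product $\langle
f_{ki},f_{lj}\rangle$ is $0$ if $i=j$ and $1/s(s-1)$ otherwise. By
\eqref{pyth}, $\lambda_k^*\lambda_k=\lambda^*\lambda/s$, and for $k\neq l$,
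\[ s(s-1)\,\lambda_k^*\lambda_l=\lambda^*\lambda-\sum a_i^2\mu_i^*\mu_i=0.\qedhere\]
\end{proof}

\section{Some criteria for arithmeticity}

\begin{proposition}\label{criterion}
Let $X$ be large. There is a finite set $F$ of isometries $V_0\ra X$ with the
following property. Let $g\in SU(V_0)(K)$ have infinite order, and let $\Lambda$
be a subgroup of an arithmetic subgroup of $SU(X)$. If
$\phi_\lambda(g)\in\Lambda$ for all $\lambda\in F$, then $\Lambda$ is arithmetic.
\end{proposition}

The proof needs three lemmata.

\subsection{Notation}
Let $\lambda:V_0\ra X$ be an isometry. A {\it relation} for $\lambda$ is a triple
\[ (\lambda',\ \kappa=\alpha\lambda+\beta\lambda',\
\kappa'=\alpha'\lambda+\beta'\lambda'), \]
where $\lambda'$ is an isometry orthogonal to $\lambda$, and
$\left(\begin{smallmatrix}\alpha&\beta\\ \alpha'&\beta'\end{smallmatrix}\right)$
is an orthogonal matrix with entries in $\{\pm\frac35,\pm\frac45\}$. By
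\eqref{span},
\begin{equation}\label{rel}
\phi_\lambda(g)=\phi_\kappa(g)\phi_{\kappa'}(g)\phi_{\lambda'}(g)^{-1}.
\end{equation}
For a set $E$ of isometries, let $\cl(E)$ be the smallest set which contains $E$,
and contains $\lambda$ whenever it contains the three members of a relation for
$\lambda$. Each element of $\cl(E)$ lies in the closure of a finite subset of $E$.

Fix an arithmetic subgroup $\Gamma$ of $U(X)$, and a norm on
$\Hom_D(V_0,X)\otimes\R$. Choose one isometry and one relation for it, and let
$\Sigma$ be the union of the $\Gamma$-orbits of these four maps. The set $\Sigma$
is discrete. Any three of the four maps form a relation for the fourth, so every
element of $\Sigma$ has a relation with members in $\Sigma$.

\begin{lemma}\label{limit}
Let $\iota\in\Sigma$ and $\gamma_j\in\Gamma$, with $\|\gamma_j\iota\|\ra\infty$.
After passing to a subsequence and multiplying the $\gamma_j$ on the right by
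elements of $\Gamma$ fixing $\iota$, there are $c_j>0$ such that $\gamma_j/c_j$
converges to an endomorphism $\ell$ of $X_\infty$ with the following properties:
$\ell\iota\neq0$, and $Y=(\ker\ell)^\perp$ is totally isotropic and isomorphic to
a submodule of $V_{0,\infty}$.
\end{lemma}

\begin{proof}
Put $Z=(\iota V_0)^\perp$. Choose a Euclidean structure on $X_\infty$ for which
$\iota V_{0,\infty}$ and $Z_\infty$ are perpendicular, and the Euclidean
complement of any submodule is a submodule. Let $g_j$ be an element of
$\gamma_jU(Z_\infty)$ whose Hilbert--Schmidt norm $c_j$ is least. Then
$c_j\ra\infty$, and we may assume that $g_j/c_j\ra\ell_0\neq0$. Since
$g_jg_j^*=1$, we have $\ell_0\ell_0^*=0$. So the image $Y_0=(\ker\ell_0)^\perp$ of
$\ell_0^*$ is totally isotropic. Also $\ell_0$ has least norm in
$\ell_0U(Z_\infty)$.

Suppose that $Y_1=Y_0\cap Z_\infty$ is non-zero. Let $Y_2\subset Z_\infty$ be the
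Euclidean complement of $Y_1^\perp$ in $X_\infty$. It is in perfect duality with
$Y_1$. So some $a\in U(Y_1\oplus Y_2)$ acts by $2$ on $Y_1$ and by $\frac12$ on
$(Y_1\oplus Y_2)/Y_1$. Now $Y_1\subset\ker\ell_0\subset Y_1^\perp$. Hence $\ell_0a$
equals $\ell_0$ on $Y_1^\perp$, and equals $\frac12\ell_0\neq0$ on $Y_2$. This
contradicts minimality. Therefore $\iota^*$ is injective on $Y_0$, and in
particular $\ell_0\iota\neq0$.

Since $Z$ is anisotropic, $\Gamma\cap U(Z)$ is cocompact in $U(Z_\infty)$. After
modifying $\gamma_j$, we may thus assume that $\gamma_j=g_jb_j$ with $b_j\ra b\in
U(Z_\infty)$. Take $\ell=\ell_0b$.
\end{proof}

\subsection{The descent}

\begin{lemma}\label{dense}
Let $\lambda\in\Sigma$, $Z=(\lambda V_0)^\perp$, $\cZ=SU(Z_\infty)^0$ and
$\Delta=\Gamma\cap\cZ$. Let $P_0\subset Z_{v_0}$ be a submodule which embeds in
$D_{v_0}^4$ and contains no non-zero vector of $Z$. Let $H_0$ be the pointwise
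stabiliser of $P_0$ in $SU(Z_{v_0})^0$. Then $H_0\Delta$ is dense in $\cZ$.
\end{lemma}

\begin{proof}
Choose a submodule $P_1\subset Z_{v_0}$ in perfect duality with the radical of
$P_0$. For every homomorphism $f:P_1\ra(P_0\oplus P_1)^\perp$, the sum of $P_0$ and
the graph of $f$ is non-degenerate. The $f$ for which this sum contains a given
vector outside $P_0$ lie in a proper affine subspace. As $Z$ is countable, we
obtain a non-degenerate $P\supset P_0$ which embeds in $D_{v_0}^8$ and contains no
non-zero vector of $Z$.

The group $H_1=SU(P^\perp)^0\subset H_0$ is simple and non-compact, so it is
generated by unipotent one-parameter subgroups. By the theorem of Ratner
\cite{Ra} and \cite[Proposition 3.2]{Sh}, the closure of $H_1\Delta$ is
$\mathbf F(\R)^0\Delta$, where $\mathbf F$ is the smallest $\Q$-subgroup of
$R_{K/\Q}SU(Z)$ containing $H_1$. Let $\fm$ be the largest $K$-subspace of
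$\su(Z)$ contained in the Lie algebra of $\mathbf F$. It is a Lie algebra over
$K$. Since $\su(P^\perp)$ is stable under $K$, it lies in $\fm\otimes_KK_{v_0}$. We
must show that $\fm=\su(Z)$.

Let $E$ be the centre of $D$, and fix an embedding $E\ra\C$ above $v_0$. Then
$\End_D(Z)\otimes_E\C=\End(T)$, and $\su(Z)\otimes_K\C$ is a classical algebra
$\fg(T)$, namely $\mathfrak{so}(T)$, $\mathfrak{sp}(T)$ or $\mathfrak{sl}(T)$. The
decomposition $P^\perp\oplus P$ gives $T=T_1\oplus T_2$, with $\dim T_1\geq52$ and
$\dim T_1>\dim T_2$. The algebra $\fm_\C$ contains $\fg(T_1)$, so it is the sum of
its isotypic components under $\fg(T_1)$. Its component in the block
$\Hom(T_1,T_2)$ is $\Hom(T_1,T_3)$ for some $T_3\subset T_2$. The remaining
components show that $T_1\oplus T_3$ is $\fm_\C$-stable.

Any $\fm_\C$-stable subspace of dimension greater than $\frac12\dim T$ meets $T_1$,
and hence contains $T_1\oplus T_3$. Thus $T_1\oplus T_3$ is the smallest such
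subspace. The corresponding right ideal of $\End(T)$ is therefore stable under
$\operatorname{Aut}(\C/E)$. So $T_1\oplus T_3$ comes from an $\fm$-stable subspace
$Z'\subset Z$. The subspace $Z'^\perp$ is $\fm$-stable and has dimension less than
$\frac12\dim Z$. For each embedding of $E$ above $v_0$, it gives a
$\fg(T_1)$-stable subspace of $T$ too small to contain $T_1$, and so contained in
$T_2$. Hence $Z'^\perp\subset P$, which forces $Z'^\perp=0$ and $T_3=T_2$.

If $\fg=\mathfrak{sl}$, the other embedding of $E$ shows in the same way that
$\Hom(T_2,T_1)\subset\fm_\C$. In all cases $\fm_\C$ contains $\fg(T_1)$ and the
off-diagonal blocks, and these generate $\fg(T)$.
\end{proof}

\begin{lemma}\label{descent}
Let $\ell$ be as in Lemma \ref{limit}. For every $\eta>0$,
\[ \Sigma\subset\cl\{\mu\in\Sigma:\|\ell\mu\|<\eta\}. \]
\end{lemma}

\begin{proof}
For $y\in Y_{v_0}$, let $R(y)$ be the smallest subspace of $X$ with $y\in
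R(y)_{v_0}$. Let $\Pi$ be the sum of those $R(y)$ which have dimension at most $5$.
The corresponding $y$ span a module of length at most $8$, so eight of them
suffice and $\dim\Pi\leq40$. Call $\lambda\in\Sigma$ {\it good} if $\lambda
V_0\cap\Pi=0$.

Take any $\lambda\in\Sigma$, with $Z,\cZ,\Delta$ as in Lemma \ref{dense}, and a
relation $(\lambda',\kappa,\kappa')$ for $\lambda$ in $\Sigma$. Each $z\in\Delta$
gives another such relation $(z\lambda',z\kappa,z\kappa')$. Let $O_1$ be the set of
$z\in\cZ$ such that $z\lambda'(V_0)$ and $\pr_Z\Pi$ meet trivially at the place
$v_1$. The orbit of $\lambda'(V_0)_{v_1}$ is open in its Grassmannian, and
$4+40\leq\dim Z$. Hence $O_1$ is non-empty, and being the complement of an analytic
set, it is open and dense. If $z\in O_1\cap\Delta$, all three members of the new
relation are good. By (D) such a $z$ exists. It is therefore enough to treat good
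$\lambda$.

Let $\lambda$ be good, and put $P_0=\pr_Z(Y_{v_0})$. We claim that $P_0$ contains no
non-zero vector of $Z$. Otherwise, let $y\in Y_{v_0}$ project to such a vector $x$.
Then $yD_{v_0}$ is free, and $R(y)\subset\lambda V_0\oplus xD$. So $R(y)\subset\Pi$
and $R(y)\cap\lambda V_0=0$. Hence $R(y)$ is a line, and $R(y)_{v_0}=yD_{v_0}$ is
totally isotropic. This is impossible, as $X$ is anisotropic.

We may assume that $\ell\lambda\neq0$. Put
\[ O_2=\{z\in\cZ:\|\ell z\lambda'\|<\tfrac18\|\ell\lambda\|\}. \]
At each archimedean $v$, the module $\pr_Z(Y_v)$ lies in a non-degenerate submodule
of $Z_v$ which embeds in $D_v^8$. Since $X$ is large, the orthogonal complement of
this submodule in $Z_v$ contains a copy of $V_{0,v}$. By (C), some $z\in\cZ$ moves
$\lambda'(V_0)$ into $Y^\perp=\ker\ell$. So $O_2$ is open and non-empty.

The group $H_0$ of Lemma \ref{dense} fixes $Y$ pointwise, so $\ell h=\ell$ for
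$h\in H_0$. It acts trivially at $v_1$. Thus $O_1\cap O_2$ is a non-empty open set,
stable under left multiplication by $H_0$. By Lemma \ref{dense} it meets $\Delta$.
This gives a relation for $\lambda$ whose members $\mu\in\Sigma$ are good and
satisfy
\[ \|\ell\mu\|\leq\tfrac45\big(1+\tfrac18\big)\|\ell\lambda\|
=\tfrac9{10}\|\ell\lambda\|. \]
Repeating this step proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $F$ be the set of $\lambda\in\Sigma$ which do not lie in
$\cl\{\mu\in\Sigma:\|\mu\|\leq\frac12\|\lambda\|\}$. Suppose that $F$ is infinite.
Then it contains a sequence $\gamma_j\iota$ as in Lemma \ref{limit}. By Lemma
\ref{descent}, $\iota\in\cl(E)$ for a finite set $E\subset\Sigma$ with
$\|\ell\mu\|<\frac12\|\ell\iota\|$ for all $\mu\in E$. Then
$\gamma_j\iota\in\cl(\gamma_jE)$, and $\|\gamma_j\mu\|<\frac12\|\gamma_j\iota\|$ for
$\mu\in E$ and large $j$. This is a contradiction, so $F$ is finite.

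By induction on the norm, $\Sigma\subset\cl(F)$. By \eqref{rel}, the group $N$
generated by the $\phi_\lambda(g)$, $\lambda\in F$, contains $\phi_\lambda(g)$ for
all $\lambda\in\Sigma$. So $\Gamma$ normalises $N$. As $N$ is infinite and lies in
an arithmetic group, $N\cap\Gamma$ is an infinite normal subgroup of $\Gamma\cap
SU(X)$. Now apply (N).
\end{proof}

\subsection{Enlarging the space}

\begin{proposition}\label{enlarge}
Let $X=X_1+X_2$ be anisotropic, where $X_1,X_2$ are large subspaces of
codimension at most $4$. Let $\Lambda$ be a subgroup of an arithmetic subgroup of
$SU(X)$. If $\Lambda\geq\Gamma(X_1)$ and $\Lambda\geq\Gamma(X_2)$, then $\Lambda$ is
arithmetic.
\end{proposition}

\begin{proof}
The algebras $\su(X_1)$ and $\su(X_2)$ generate $\su(X)$, since together they
contain the off-diagonal block belonging to $X_1\cap X_2$. By (D), the closure of
$\Lambda$ in $\prod_{v\in S}SU(X_v)$ therefore contains the identity component. Put
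$R_0=X_1^\perp$. For every $\gamma\in\Lambda$ we have $\Lambda\geq\Gamma((\gamma
R_0)^\perp)$.

Let $\lambda:V_0\ra X$ be an isometry. Suppose that
$\gamma_1,\gamma_2,\gamma_3\in\Lambda$ are such that the sum
\[ R=\lambda V_0+\gamma_1R_0+\gamma_2R_0+\gamma_3R_0 \]
is direct. There is a unique map $\tau:V_0\ra R$ orthogonal to $\lambda$ such that
the images of $\tau$, $3\lambda+4\tau$ and $4\lambda-3\tau$ are orthogonal to
$\gamma_1R_0$, $\gamma_2R_0$ and $\gamma_3R_0$ respectively. Indeed these conditions
prescribe $\tau^*$ on each summand.

We can make $\tau$ as small as we like at all $v\in S$. At such a place $V_0$ is
positive definite, so by (C) some element of $SU(X_v)^0$ moves $R_0$ into
$(\lambda V_0)^\perp_v$. Three generic translates of its image under
$SU((\lambda V_0)_v^\perp)^0$ have a direct and non-degenerate sum. For this real
configuration $\tau=0$, and $\tau$ varies continuously nearby. Choose the
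$\gamma_i\in\Lambda$ to approximate it at every $v\in S$. Then $R$ is a direct sum,
and $1-\tau^*\tau$ defines a form on $V_0$ which is positive definite at $S$.

Since $\dim R\leq16$, (H) gives $\tau':V_0\ra R^\perp$ with
$\tau'^*\tau'=1-\tau^*\tau$. Put $\lambda'=\tau+\tau'$. Then
$(\lambda',\frac15(3\lambda+4\lambda'),\frac15(4\lambda-3\lambda'))$ is a relation for
$\lambda$, and each of its members maps $V_0$ into one of the spaces
$(\gamma_iR_0)^\perp$. Let $g$ be an element of infinite order in an arithmetic
subgroup of $SL_1(B)$. By \eqref{rel}, $\phi_\lambda(g^k)\in\Lambda$ for some
$k\geq1$. One $k$ serves for all $\lambda$ in a finite set, so Proposition
\ref{criterion} applies.
\end{proof}

\section{The quadratic spaces $M(n)$}

The constants in this section depend on $n$, but {\bf not} on $K$ or $\delta$.

\subsection{The group Spin$(n)$ over $\Q$}
Let $n\geq16$, and let $\Omega$ be the image of $\Spin_n(\Q)$ in $SO_n(\Q)$, for the
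sum of $n$ squares. Every isometry between subspaces of $\Q^n$ of dimension at most
$4$ extends to an element of $\Omega$. For the complement represents every positive
rational, so reflections in it can correct the determinant and the spinor norm.

\begin{lemma}\label{spin}
There is a constant $k_0(n)$ such that every finite subset of $\Omega$ lies in a
subgroup of $\Omega$ with $k_0(n)$ generators.
\end{lemma}

\begin{proof}
Write $G=\Spin_n$. The group $G(\Z[\frac12])$ is a cocompact lattice in $G(\Q_2)$, so
it is finitely generated. Let $T$ be a finite set of odd primes. Choose $\gamma\in
G(\Q)$ lying in none of the $G(\Z_p)$, $p\in T$, and put $\Lambda=\langle
G(\Z[\frac12]),\gamma\rangle$.

By strong approximation, the closure $\overline\Lambda$ of $\Lambda$ in the
restricted product of the $G(\Q_p)$, $p$ odd, contains $\mathcal K=\prod G(\Z_p)$.
So $\overline\Lambda=\Lambda\mathcal K$ and $\Lambda=G(\Q)\cap\overline\Lambda$. For
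$p\in T$, the group $\overline\Lambda\cap G(\Q_p)$ contains $G(\Z_p)$ and is
normalised by $\gamma$. The maximal parahoric subgroup $G(\Z_p)$ is a maximal proper
subgroup of $G(\Q_p)$ and is its own normaliser. Hence $\overline\Lambda\supset
G(\Q_p)$. Thus $\Lambda$ contains every element of $G(\Q)$ which is integral outside
$T\cup\{2\}$.
\end{proof}

\subsection{Unit vectors}
Write the vectors of $M(n)$ as pairs $(p,q)\in K^n\times K^n$, with norm
$|p|^2+\delta|q|^2$.

\begin{proposition}\label{orbit}
Let $n\geq16$. Every finite set of unit vectors in $M(n-5)\subset M(n)$ lies in the
orbit of $(e_1,0)$ under a subgroup of $O(M(n))(K)$ with $2k_0(n)+1$ generators.
\end{proposition}

\begin{proof}
The rational points of the conic $c^2+\delta s^2=1$ are Zariski dense in its
restriction of scalars. So we can choose one, $(c_0,s_0)$, such that
$\theta=2c_0^2-1$ generates $K$ over $\Q$ and $\theta'=2c_0s_0\neq0$. Then
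$1-\theta^2=\delta\theta'^2$. For non-zero $x,y\in\Q^n$ with $|x|^2=|y|^2$, let
$R_{x,y}$ be the rotation
\[ (x,0)\mapsto(c_0x,s_0y),\qquad(0,y)\mapsto(-\delta s_0x,c_0y), \]
which is the identity on the orthogonal complement of this plane. Put
$u_0=\prod_{i=1}^4R_{e_i,e_i}$, and let $\mathcal H$ be the group generated by $u_0$
and $\Omega\times\Omega$. By Lemma \ref{spin}, it suffices to show that every unit
vector of $M(n-5)$ lies in $\mathcal H\cdot(e_1,0)$.

{\it Step 1. $\mathcal H$ contains every $R_{x,y}^2$.} After conjugating by
$\Omega\times\Omega$, we may assume that $x=y=x_1\in\Q^4$. Extend $x_1$ to an
orthogonal basis $x_1,\dots,x_4$ of $\Q^4$. Then $u_0=\prod R_{x_i,x_i}$. Choose
$\omega\in\Omega$ which fixes $x_1$ and negates $x_2,x_3,x_4$. Conjugation by
$(1,\omega)$ fixes the first factor of $u_0$ and inverts the others. The product of
$u_0$ and this conjugate is $R_{x_1,x_1}^2$.

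{\it Step 2. Polynomial unit vectors.} On $\Q[t]^n\times\Q[t]^n$ consider the form
\[ N(p,q)=|p|^2+(1-t^2)|q|^2 . \]
The specialisation $(p,q)\mapsto(p(\theta),\theta'q(\theta))$ takes it to the form of
$M(n)$. We claim that if $N(p,q)=1$, then the specialisation of $(p,q)$ lies in
$\mathcal H\cdot(e_1,0)$.

We use induction on $d=\max(\deg p,\deg q+1)$. If $d=0$, then $q=0$ and $p\in\Omega
e_1$. Let $d\geq1$. Let $x$ be the coefficient of $t^d$ in $p$, and $y$ that of
$t^{d-1}$ in $q$. The coefficient of $t^{2d}$ in $N$ shows that $|x|^2=|y|^2\neq0$.
Write $p=\alpha x+p'$ and $q=\beta y+q'$, with $p'\perp x$ and $q'\perp y$. Then $\deg
p'\leq d-1$ and $\deg q'\leq d-2$. The coefficient of $t^{2d-1}$ in $N$ shows that
\[ \alpha=t^d+at^{d-1}+\cdots,\qquad\beta=t^{d-1}+at^{d-2}+\cdots \]
with the same $a$ (and $a=0$ if $d=1$). The substitution
\[ (\alpha,\beta)\mapsto\big(t\alpha+(1-t^2)\beta,\ t\beta-\alpha\big) \]
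therefore lowers $d$. It preserves $N$ and specialises to $R_{x,y}^{-2}$. The claim
follows from Step 1.

{\it Step 3. Interpolation.} It remains to lift a unit vector of $M(n-5)$ to a
polynomial unit vector. Let $\chi$ be the minimal polynomial of $\theta$. Since
$K=\Q[t]/(\chi)$, the vector lifts to some $\xi\in\Q[t]^{n-5}\times\Q[t]^{n-5}$ with
$N(\xi)\equiv1\pmod\chi$. Replacing $\xi$ by $\frac12(3-N(\xi))\xi$, we may assume that
$N(\xi)\equiv1\pmod{\chi^2}$. For $r\in\Q[t]$ we have
\[ 1-N\big((1-\chi^2r)\xi\big)=\chi^2b,\qquad
b=\frac{1-N(\xi)}{\chi^2}+N(\xi)(2r-\chi^2r^2). \]
At each point of $[-1,1]$ we have $N(\xi)\geq0$, so $b$ is a concave function of the
value of $r$. It is positive for some value of $r$: take $r=\chi^{-2}$ if $\chi\neq0$,
and $r$ large if $\chi=0$. By a partition of unity and the Weierstrass theorem, we can
choose $r\in\Q[t]$ with $b>0$ on $[-1,1]$.

Put $t=(1-z^2)/(1+z^2)$ and take an integer $k>\deg b$. Then $(1+z^2)^{2k}b$ is an even
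positive polynomial in $z$. By Pourchet's theorem \cite{Po}, a positive polynomial in
$\Q[z]$ is a sum of five squares. Averaging over $z\mapsto-z$, we get
\[ (1+z^2)^{2k}b=\sum_{i=1}^5\big(A_i(z^2)^2+z^2B_i(z^2)^2\big), \]
with $\deg A_i\leq k$ and $\deg B_i\leq k-1$. Now $1/(1+z^2)$ and $z^2/(1+z^2)$ are
polynomials in $t$, and $4z^2/(1+z^2)^2=1-t^2$. Hence $b=N(\zeta)$ for some
$\zeta\in\Q[t]^5\times\Q[t]^5$. The vector with components $(1-\chi^2r)\xi$ and
$\chi\zeta$ has norm $1$ and specialises to the given vector.
\end{proof}

\subsection{Boolean families}
Two subspaces of an anisotropic quadratic space are {\it compatible} if their
orthogonal projections commute. A family $\cC$ of subspaces is {\it Boolean} if it
contains $P\cap P'$ and $P+P'$ whenever $P,P'\in\cC$ are compatible.

\begin{proposition}\label{boolean}
Let $n\geq16$ be a power of two. There are constants $m(n)$ and $k_1(n)$ with the
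following property. For every finite set $E$ of unit vectors in $M(n-5)$, there are at
most $k_1(n)$ subspaces of $M(n)\otimes K^{m(n)}$ such that any Boolean family
containing them contains all the lines $K(\xi\otimes e_1)$, $\xi\in E$.
\end{proposition}

\begin{proof}
Put $M=M(n)$. Let $w_1=1,\dots,w_s$ be a frame of $\End_KM$, and put $m=m(n)=s!$. Let
$\cC$ be a Boolean family in $M\otimes K^m$. We shall require that $\cC$ contain
certain subspaces, whose number depends only on $n$.

First note the following rule. Let $P\subset M$ be a line, and let $\sigma_i:M\ra
M\otimes K^m$ be mutually orthogonal similitudes with all $\sigma_iP\in\cC$. If
$\sigma\neq0$ lies in their span $\cS$ and $\sigma M\in\cC$, then $\sigma P\in\cC$.
Indeed, inside $M\otimes\cS$, the subspaces $\sum\sigma_iP=P\otimes\cS$ and $\sigma
M=M\otimes K\sigma$ are compatible, and their intersection is $\sigma P$.

Let $\mathcal P$ be the set of lines $P\subset M$ such that $w_iP\otimes e_j\in\cC$ for
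all $i,j$. We require $sm$ lines to lie in $\cC$, so that $K(e_1,0)\in\mathcal P$.

Let $u$ be one of the generators given by Proposition \ref{orbit} for $E$, or the
inverse of one. Fix $l\leq s$ and $j\leq m$. Apply Lemma \ref{split} with $e=e_j$ and
$\lambda=w_lu=\sum a_iw_i$. We require that $\cC$ contain the subspaces
\[ M\otimes f_{ki},\qquad\lambda_kM,\qquad M\otimes e_j\qquad(1\leq k,i\leq s). \]
Let $P\in\mathcal P$, and use the rule three times. The maps $w_i\otimes
e_1,\dots,w_i\otimes e_m$ give $w_iP\otimes f_{ki}\in\cC$. For fixed $k$, the maps
$w_i\otimes f_{ki}$ then give $\lambda_kP\in\cC$. Finally the maps $\lambda_k$ give
$w_luP\otimes e_j\in\cC$.

Imposing these requirements for all $u,l,j$, we obtain $u\mathcal P\subset\mathcal P$
for all $u$. Hence $K\xi\in\mathcal P$ for every $\xi\in E$.
\end{proof}

\section{Classical groups of large rank}

\subsection{A bounded number of generators}

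\begin{proposition}\label{bounded}
There are absolute constants $N\geq16$ and $k$ with the following property. Every
arithmetic subgroup of $SU(V_0\otimes K^N)$ contains $k$ elements generating a group
$\Lambda$ with $\Lambda\geq\Gamma(W)$, where $W=V_0\otimes K^{16}\subset V_0\otimes K^N$.
\end{proposition}

\begin{proof}
Put $X=V_0\otimes K^N$, and let $F$ be the set given by Proposition \ref{criterion} for
$W$. Let $\mu_1,\dots,\mu_s$ be a frame of $\Hom_D(V_0,W)$, so that $s\leq1024$, and put
$m=s!$. For large $N$, $X$ contains $W\otimes K^{2m-1}$, with $W=W\otimes e_1$. Inside
$\Q^{2m-1}$ take two copies $\Q e_1\perp E_1$ and $\Q e_1\perp E_2$ of $\Q^m$, with
$E_1\perp E_2$. Apply Lemma \ref{split}, with $e=e_1$, to each copy. For $\lambda\in F$ we
obtain maps $\lambda^a_l:V_0\ra X$, where $a=1,2$ and $1\leq l\leq s$.

Fix $a$ and $l$. All the $\lambda_l^a$, $\lambda\in F$, lie in the span $\cS$ of the
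mutually orthogonal similitudes $\mu_i\otimes f_{li}$. Give $\cS$ the form
$s\,\sigma^*\sigma'$. The $\lambda^a_l$ are then unit vectors. This form is positive
definite at $S$, so by (H) it embeds in $M(n-5)$, with $n=2048$. Put $M'=M(n)\otimes
K^{m(n)}$ and identify $\cS$ with a subspace of $M(n-5)\otimes e_1$. Evaluation
$V_0\otimes\cS\ra X$ is a similitude of ratio $1/s$. If $N$ exceeds an absolute constant,
(H) and Witt's theorem extend it to a similitude $V_0\otimes M'\ra X$.

For a subspace $P\subset M'$ and $g\in SL_1(B)$, let $\psi_P(g)\in SU(X)$ act as $g\otimes1$
on the image of $V_0\otimes P$, and trivially on the orthogonal complement. If $P$ and $P'$
are compatible, then
\begin{equation}\label{comm}
\begin{gathered}
{[\psi_P(g),\psi_{P'}(g')]}=\psi_{P\cap P'}([g,g']),\\
\psi_{P+P'}(g)=\psi_P(g)\,\psi_{P'}(g)\,\psi_{P\cap P'}(g)^{-1}.
\end{gathered}
\end{equation}
Proposition \ref{boolean}, applied to the vectors $\lambda_l^a$, $\lambda\in F$, gives at
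most $k_1(n)$ subspaces $P$ of $M'$. Letting $a$ and $l$ vary, we get at most $2sk_1(n)$
homomorphisms $\psi_P$.

An arithmetic subgroup of $SL_1(B)$ is Zariski dense, so it contains a free group
$\Phi=\langle x,y\rangle$ of rank two. After replacing $x,y$ by powers, we may assume that
all the chosen $\psi_P(x)$ and $\psi_P(y)$ lie in the given arithmetic subgroup of $SU(X)$.
Let $\Lambda$ be the group they generate. It has at most $4sk_1(n)$ generators, and this
number is bounded absolutely.

For fixed $a,l$, consider the subspaces $P\subset M'$ such that $\psi_P(\Phi')\subset\Lambda$
for some non-trivial normal subgroup $\Phi'$ of $\Phi$. Non-trivial normal subgroups of $\Phi$
are non-abelian, and any two of them intersect non-trivially. By \eqref{comm}, these subspaces
therefore form a Boolean family. By Proposition \ref{boolean}, the family contains the lines
$K\lambda^a_l$. So there is one non-trivial normal subgroup $\Phi'$ with
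\[ \phi_{\lambda_l^a}(\Phi')\subset\Lambda\qquad\text{for all }\lambda\in F\text{ and all }a,l. \]

The span of $\lambda^a_1,\dots,\lambda^a_s$ is the orthogonal sum of $K(\lambda\otimes e_1)$
and the span of the differences $\lambda^a_l-\lambda^a_{l'}$. By Lemma \ref{split}(a), these
differences take values in $W\otimes E_a$. By \eqref{span}, for $g\in\Phi'$,
\[ \prod_l\phi_{\lambda_l^a}(g)\in\phi_\lambda(g)\cdot U(W\otimes E_a). \]
Take this product for $a=1$ and $g$, and for $a=2$ and $g'\in\Phi'$. The spaces $W$,
$W\otimes E_1$ and $W\otimes E_2$ are mutually orthogonal, so the commutator of the two
products is $\phi_\lambda([g,g'])$. This element lies in $\Lambda$ for every $\lambda\in F$.
Choose $g,g'$ which do not commute, and apply Proposition \ref{criterion} to $\Lambda\cap
SU(W)$.
\end{proof}

\subsection{Two generators}
Let $\Gamma_0$ be an arithmetic subgroup of $SU(V)$.

\begin{lemma}\label{shift}
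Let $J\geq1$, and suppose that $r_0$ is large enough in terms of $J$. There are $h\in\Gamma_0$
and an isometry $\iota:V_0\ra V$ such that

{\rm (a)} $h^i\iota$ and $h^j\iota$ are orthogonal whenever $0<|i-j|\leq J$;

{\rm (b)} the spaces $X_j=\sum_{0\leq i<j}h^i\iota V_0$ exhaust $V$.
\end{lemma}

\begin{proof}
By (H), $V$ contains $V_0\otimes B^{J+1}$. Let $h$ act on the $i$-th copy of $B$ by left
multiplication by an element $h_i\in SL_1(B)$, and trivially on the rest of $V$. If the $h_i$
lie in a small enough arithmetic subgroup, then $h\in\Gamma_0$. Let $2c_i$ be the reduced trace
of $h_i$. By (D), we can arrange that at every $v\in S$, $c_i$ is as close as we like to
$\cos\frac{(2i-1)\pi}{2J+2}$, for $1\leq i\leq J+1$.

Let $T_j$ be the Chebyshev polynomials. The $c_i$ are distinct, so the equations
\[ \sum_ia_i=1,\qquad\sum_ia_iT_j(c_i)=0\quad(1\leq j\leq J) \]
have a unique solution in $K$. For the exact cosines the solution is $a_i=1/(J+1)$. So we may
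assume that the $a_i$ are positive at $S$. By the Hasse--Minkowski theorem, $a_i$ is then the
reduced norm of some $x_i\in B$. The vector $x=(x_i)$ satisfies $\langle
h^jx,x\rangle=\sum_ia_iT_j(c_i)$. Hence $\iota=1\otimes x$ satisfies (a).

Property (a) persists if $h$ is replaced by $hz$ with $z\in SU(X_J^\perp)$. Property (b) is a
Zariski open condition on $z$, and $\Gamma_0\cap SU(X_J^\perp)$ is Zariski dense by (D). So it is
enough to achieve (b) with some $z\in SU(X_J^\perp)(K)$.

Choose $z$ for which the union $R$ of the spaces $X_j$ formed with $h'=hz$ has the largest
dimension. Suppose that $R\neq V$. Let $j\geq J$ be the last index with $X_j\neq R$. Then $R\cap
X_j^\perp$ is a proper non-zero subspace of the anisotropic space $X_j^\perp$, so some $z'\in
SU(X_j^\perp)(K)$ does not preserve it. The element $h'z'$ gives the same $X_{j+1}=R$ as $h'$,
but it does not preserve $R$. This contradicts maximality.
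\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $N,k$ be as in Proposition \ref{bounded}. Take $J=2^{k+1}N$, and let $h,\iota$ be as in Lemma
\ref{shift}. The maps $\iota,h\iota,\dots,h^{N-1}\iota$ identify $X_N$ with $V_0\otimes K^N$, and
$X_{16}$ with $W$. So there are $g_1,\dots,g_k\in\Gamma_0\cap SU(X_N)$ generating a group
$\Lambda_0\geq\Gamma(X_{16})$. Put $s_i=2^iN$ and
\[ a=\prod_{i=1}^kh^{s_i}g_ih^{-s_i}\in\Gamma_0,\qquad\Lambda=\langle a,h\rangle. \]

The spaces $h^{jN}X_N$, $|j|<2^k$, are mutually orthogonal, and the differences $s_l-s_i$,
$l\neq i$, are distinct. Hence
\[ h^{-s_i}ah^{s_i}=g_ib_i,\qquad b_i=\prod_{l\neq i}h^{s_l-s_i}g_lh^{s_i-s_l}, \]
where the $b_i$ commute with one another and with $\Lambda_0$. The group generated by the
$g_ib_i$ therefore has the same commutator subgroup as $\Lambda_0$. By (N),
$\Lambda\geq\Gamma(X_{16})$.

Suppose that $\Lambda\geq\Gamma(X_j)$, with $j\geq16$. Conjugating by $h$, we get
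$\Lambda\geq\Gamma(hX_j)$. The spaces $X_j$ and $hX_j$ are large, have sum $X_{j+1}$, and have
codimension at most $4$ in it. By Proposition \ref{enlarge}, $\Lambda\geq\Gamma(X_{j+1})$. By
induction and Lemma \ref{shift}(b), $\Lambda$ has finite index in $\Gamma_0$.
\end{proof}

\section{Lattices in Lie groups}

\subsection{Proof of Theorem \ref{main}}
By the arithmeticity theorem \cite{M}, the lattice is commensurable with the image of an
arithmetic subgroup of an absolutely almost simple group $G$ over a number field $K$. The group
$G$ is anisotropic because the lattice is uniform. It has real rank at least $r_0>8$ at some
place, and is not of type A. So it is of type B, C or D, and is not a triality form. By the
classification over number fields \cite[\S2.3]{PR}, $G$ is isogenous to $SU(V)$ for an anisotropic
space $V$ over $K$ or over a quaternion division algebra. Now apply Theorem \ref{forms}.

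\subsection{Proof of Corollary \ref{cor}}
The two-generated subgroup contains a normal subgroup $\Gamma'$ of finite index in $\Gamma$. Its
two generators, together with lifts of generators of $\Gamma/\Gamma'$, generate $\Gamma$. This
proves (a).

For (b) we follow the plan of \cite{LS}, keeping track of the degree of the number field. By
\cite[Theorem 1.1]{LS} we may assume that $\Gamma$ is uniform. Let $v$ be its covolume, and let
$C$ denote various constants depending only on $H$.

A maximal lattice containing $\Gamma$ normalises the image of a principal arithmetic subgroup
$\Lambda=G(K)\cap\prod_wP_w$. Here $G$ is simply connected and the $P_w$ are parahoric subgroups.
This image has index at most $v^C$ in the maximal lattice \cite[Proposition 2.1]{LS}. The inverse
image $\Lambda'$ of $\Gamma$ in $\Lambda$ has index at most $v$, and its image has index at most
$v^C$ in $\Gamma$. By (a), it suffices to bound $d(\widehat{\Lambda'})$ by $C\log v$. For our
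groups the congruence kernel is central \cite[Theorem 9.24]{PR}, and hence finite cyclic
\cite[\S3.5 and Theorems 2, 3]{PrR}. So it suffices to bound $d(U)$, where $U$ is the closure of
$\Lambda'$ in $\prod_wP_w$.

Let $q_w$ be the order of the residue field at $w$, and let $T$ be the set of $w$ for which $P_w$
is not hyperspecial. The covolume of $\Lambda$ is at most $v^C$. Prasad's formula \cite[Theorem
3.7, Proposition 2.10]{Pr} expresses it as a product of factors which, in large rank, are all at
least $1$. The archimedean factor is at least $2^{[K:\Q]}$. Each $w\in T$ contributes at least
$q_w$, through its local factor or through the relative discriminant. Hence
\begin{equation}\label{vol}
2^{[K:\Q]}\prod_{w\in T}q_w\leq v^C .
\end{equation}

Let $P_w^+$ be the pro-unipotent radical of $P_w$, and $S_w=P_w/P_w^+$, so that $|S_w|\leq q_w^C$.
The group $\prod_{w|p}P_w^+$ embeds in $GL_n(O_K\otimes\Z_p)$, with $n$ depending only on $H$. In
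the latter group the congruence subgroup of level $p^2$ is uniform of dimension $n^2[K:\Q]$, and
has index at most $p^{2n^2[K:\Q]}$. So every closed subgroup of the pronilpotent group
$\prod_wP_w^+$ has at most $C[K:\Q]$ generators. It remains to treat the image $\overline U$ of $U$
in $\prod_wS_w$, which has index at most $v$.

For $w\notin T$, the group $S_w$ is quasi-simple and has no proper subgroup of index less than
$q_w$. Let $T'$ be the finite set of $w\notin T$ with $S_w\not\subset\overline U$. Then
\[ \overline U=U'\times\prod_{w\notin T\cup T'}S_w,\qquad U'\subset\prod_{w\in T\cup T'}S_w . \]
Order $T\cup T'$. Let $U_w^+$ and $U_w^-$ be the projections to $S_w$ of
$U'\cap\prod_{w'\geq w}S_{w'}$ and $U'\cap\prod_{w'\leq w}S_{w'}$. For either sign, the index of
$U'$ is $\prod_w[S_w:U_w^\pm]$. Also $[U_w^+,U_w^-]\subset U'$. So for $w\in T'$ at least one of
$U_w^\pm$ is a proper subgroup of the perfect group $S_w$. Hence $\prod_{w\in T'}q_w\leq v^2$.
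With \eqref{vol}, this gives $|U'|\leq v^C$ and $d(U')\leq C\log v$.

Finally, at most $[K:\Q]$ places lie above each prime. So $\prod_{w\notin T\cup T'}S_w$ is a product
of at most $[K:\Q]$ groups, each a product of quasi-simple groups with pairwise non-isomorphic simple
quotients. Each of these groups has two topological generators. Altogether $d(U)\leq C([K:\Q]+\log
v)$, and \eqref{vol} completes the proof.

\end{document}
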